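\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Uh}{\widehat{U}}

\begin{document}

\title{Polynomial Growth of Legendrian Knots and Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count Legendrian knots, links and graphs of a fixed type in $(S^3,\xi_{std})$.
We prove that in every link type the number of Legendrian isotopy classes with $tb\ge -t$ is bounded by a polynomial in $t$.
We prove corresponding bounds for transverse knots and for Legendrian graphs.
The main step shows that a non-split Legendrian graph can be enlarged by edges of any prescribed topological type, with at most linear twisting on the new edges.
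\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In this paper we bound the number of Legendrian knots, links and graphs of an arbitrary fixed type in $(S^3,\xi_{std})$.
In \cite{OP}, O'Donnol and Pavelescu extended the Thurston-Bennequin number, $tb$, and the rotation number, $rot$, to Legendrian graphs, and asked which spatial graphs these invariants classify.
They found two classes for each pair $(tb,rot)$ for the planar lollipop graph, and four for the planar handcuff graph.
Classifications exist only for special types, among them the unknot (see \cite{EF}), torus knots (see \cite{EH}), twist knots (see \cite{ENV}) and planar $\Theta$-graphs (see \cite{LO}).
For a general type, the basic question is how much the classical invariants can miss.

In \cite{CGH}, Colin, Giroux and Honda proved that a knot type contains finitely many Legendrian knots with each value of $tb$.
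It follows from work of Dynnikov and Prasolov \cite{DP1} that those with $tb=-t$ have grid diagrams of size $t$ plus a constant. This gives a bound which grows factorially in $t$.
Better bounds are known for particular families, see for example \cite{FV}.
A folklore conjecture, recorded in \cite[Conjecture 1.1]{DP2}, asks for finitely many non-destabilizable representatives in each link type. A type with this property has polynomial growth.
For graphs the property already fails for the planar $\Theta$-graph, as Lambert-Cole and O'Donnol showed in \cite{LO}.
We prove that polynomial growth holds for every type.

\begin{theorem}\label{links}
For every oriented link type there are constants $C$ and $d$ such that, for all $t\ge1$, at most $Ct^d$ Legendrian isotopy classes of this type have $tb\ge -t$ on every component.
For a knot type, such a bound also holds for the transverse isotopy classes with self-linking number at least $-t$.
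\end{theorem}

In Section \ref{backg}, we define the type of a Legendrian graph $L$, and a number $\|L\|$ which measures the total twisting of the contact planes along its edges. Theorem \ref{links} follows from a statement about all graphs, which we prove in Section \ref{count}.

\begin{theorem}\label{graphs}
For every Legendrian graph $K$ there are constants $C$ and $d$ such that, for all $t\ge1$, at most $Ct^d$ Legendrian isotopy classes $L$ of type $K$ have $\|L\|\le t$.
If $K$ is non-split and is a subcomplex of a triangulation of $S^3$ with $E$ edges, one may take $d=3E$.
If $K$ is $3$-edge-connected, such a bound also holds for the classes with $tb\ge -t$ on every cycle.
\end{theorem}

Graphs are needed even in the case of knots. We add edges to $L$ until it is the $1$-skeleton of a cell decomposition, and we recover $L$ from the twisting of these edges.
Legendrian approximation, as in \cite{OP}, provides the new edges but gives no control of their twisting. Our main technical result provides this control.

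\begin{theorem}\label{extend}
Let $K\subset G_0$ be Legendrian graphs with the same vertices, with $K$ non-split. There is a constant $C$ such that every Legendrian graph $L$ of type $K$ is, after a Legendrian isotopy, the subgraph corresponding to $K$ in a Legendrian graph $L'$ of type $G_0$ with
$$\|L'\|\le C(\|L\|+1).$$
\end{theorem}

In Section \ref{skeleta}, we put the contact structure in a standard form, with the twisting of the new edges as small as possible.
In Section \ref{limits}, we show that a failure of Theorem \ref{extend} produces, after rescaling, a measured lamination in the complement of $K$ which is approximated by tori.
In Section \ref{nolimit}, we show that this lamination cannot exist.

Minimizing the twisting of a Legendrian skeleton, finding regions fibered by Legendrian arcs, and untwisting along tori are ideas from \cite{CGH}.
The passage to a measured limit follows Morgan and Shalen \cite{MS}, and Lemma \ref{disks} is a least weight argument in the spirit of Floyd and Oertel \cite{FO}.
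What is new is an estimate that is uniform in $tb$, with no assumption on the topology of the complement.
The constant $C$ comes from a compactness argument and we do not estimate it. We neither use nor decide the conjecture mentioned above.

\section{Background}\label{backg}

\subsection{Legendrian Graphs}
A \emph{Legendrian graph} is an embedded finite graph with Legendrian edges, no two of which leave a vertex in the same direction.
We allow loops and multi-edges, but no isolated vertices. A link is regarded as a graph with one vertex on each component.
A graph is \emph{non-split} if no sphere in its complement separates it.
After a Legendrian isotopy, each vertex has a chart with contact form $dz+r^2d\varphi$ in which the graph is a union of rays in the plane $z=0$. We always assume this.
When a construction produces corners in an edge, we remove them by the standard smoothing of \cite{OP}, which does not change the contact framing.

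\begin{definition}
Fix a Legendrian graph $K$. A \emph{marking} of $K$ is an orientation preserving diffeomorphism $\phi$ of $S^3$ such that $\phi(K)$ is Legendrian and $\phi$ is a coorientation preserving contactomorphism near the vertices.
For an edge $e$, the \emph{twisting} $t_e\in\Z$ is the number of right-handed turns of $\phi^*\xi_{std}$ relative to $\xi_{std}$ along $e$.
A Legendrian graph $L$ has \emph{type $K$} if it is Legendrian isotopic to some $\phi(K)$. We denote by $\|L\|$ the minimum of $\sum_e|t_e|$ over all such markings.
\end{definition}

A stabilization of $e$ lowers $t_e$ by one. For every cycle $\gamma$ of $K$,
\begin{equation}\label{tb}
tb(\phi(\gamma))=tb(\gamma)+\sum_{e\subset\gamma}t_e.
\end{equation}

\begin{remark}
For links this is the usual notion of type. In general it is the flat vertex type, with a coorientation at each vertex.
If all valences are at most three, a topological type is a union of finitely many types, given by the cyclic orders at the vertices. This is because a sphere with at most three marked points has trivial pure mapping class group.
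\end{remark}

\subsection{Convex Surfaces}
In $(S^3,\xi_{std})$ the number $tb$ is bounded above in each knot type, and $tb\le-1$ for unknots.
Two tight contact structures on a ball which agree near the boundary are isotopic relative to the boundary.
Every coorientation preserving contactomorphism of $(S^3,\xi_{std})$ is contact isotopic to the identity. For these results see \cite{El}.

A disk has a \emph{ruled collar} if a collar of its boundary is foliated by parallel Legendrian curves, along which the contact planes twist negatively relative to the disk.
The boundary points where the disk is tangent to the contact planes are its \emph{tangencies}.
We use the following facts about such a disk $D$ in a tight contact manifold, see \cite{Gi} and \cite[Section 3]{H}.
\begin{enumerate}
\item[(C1)] A small isotopy, fixed near $\partial D$, makes $D$ convex. The dividing set consists of arcs, which we call \emph{chords}. Their endpoints alternate with the tangencies.
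\item[(C2)] Suppose a singular foliation is divided by the chords and agrees with the characteristic foliation near $\partial D$. It becomes the characteristic foliation after an isotopy of $D$ in a neighborhood of $D$, fixed near $\partial D$. The characteristic foliation determines the germ of the contact structure up to isotopy.
\item[(C3)] Suppose there are at least two chords, and one of them cuts off a single tangency. After such an isotopy, $D$ contains a bypass attached to $\partial D$ between the two neighboring tangencies.
\end{enumerate}
A bypass along a Legendrian arc exhibits the arc as a stabilization, see \cite{EH}.

\subsection{Systems of Isometries}
A \emph{system of isometries} consists of finitely many compact intervals and finitely many isometries between open subintervals, called \emph{bases}.
These isometries and their inverses generate \emph{orbits}.
A point is \emph{regular} if its orbit contains no endpoint of a base and no fixed point of an orientation reversing composition. All but countably many points are regular.
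The following is Imanishi's theorem, see \cite[Theorem 3.1]{GLP}.

\begin{theorem}\label{imanishi}
After removing finitely many points, the intervals are a disjoint union of finitely many invariant open sets. In each of them, either every orbit is finite or every orbit is dense.
\end{theorem}

A set $X$ of the second kind is a \emph{minimal component}. Its orbits are uniformly dense: for each open interval $J\subset X$ there is an $r$ such that every regular point of $X$ is carried into $J$ in at most $r$ steps.
Indeed, a one-sided germ of $X$ at one of its endpoints has an infinite orbit, since otherwise nearby orbits would be finite. So this germ is carried into $X$, and then into $J$. The claim now follows from compactness of the closure of $X$.

\section{Legendrian skeleta}\label{skeleta}

Fix $K\subset G_0$ as in Theorem \ref{extend}, possibly with $G_0=K$. Triangulate $S^3$ so that $G_0$ is a subcomplex, and choose one $1$-simplex in each edge of $G_0$.
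The rest of $G_0$ is a forest with one vertex of $K$ in each tree. Extend it to a spanning forest of the $1$-skeleton with the same property.

Thickening gives a handle decomposition of $S^3$. It has a $0$-handle at each vertex of $K$, a $1$-handle for each $1$-simplex outside the forest, a $2$-handle for each triangle and a $3$-handle for each tetrahedron.
Let $H$ be the union of the $0$- and $1$-handles. We call the cores of the $2$-handles \emph{faces}.
Extending the cores of the $1$-handles to the vertices gives a graph $G\supset G_0$, which we make Legendrian without moving $G_0$. The edges of $G$ which are not in $K$ are \emph{auxiliary}.

\begin{definition}
A \emph{position} is a marking $\phi$ of $G$ with $t_e\le0$ on all auxiliary edges. Its \emph{weight} is the sum of $|t_e|$ over the auxiliary edges.
It is \emph{minimal} if it has the least weight among positions with the same Legendrian isotopy class of $\phi(K)$ and the same twisting on the edges of $K$.
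\end{definition}

Every marking of $K$ can be isotoped to a position, keeping $K$ fixed: approximate the auxiliary edges by Legendrian arcs and stabilize them.
An auxiliary edge with positive twisting can always be stabilized to twisting zero. So, to show that a position is not minimal, it is enough to increase some negative auxiliary twistings while keeping $K$ and the other twistings fixed.
We work with the contact structure $\xi=\phi^*\xi_{std}$, for which $G$ itself is Legendrian.

\subsection{Tubes.}
Let $N$ be a standard neighborhood of $G$ in $(S^3,\xi_{std})$, the product of its Legendrian ribbon with an interval.
It carries a contact vector field, tangent to $G$, whose flow shrinks $N$ into any given neighborhood of $G$.
We may assume that each edge passes along the axis of a long cylinder $\{u^2+v^2\le1\}\times[0,\theta_0]$ in $N$, on which the contact form is $du+v\,d\theta$ and the vector field is $-u\partial_u-v\partial_v$.

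We use two $2\pi$-periodic tubes around the axis. The \emph{negative tube} is $\{u^2+v^2\le\frac14\}$. In the coordinates $x+iy=e^{-i\theta}(u+iv)$ the contact form is
\begin{equation}\label{model}
\cos\theta\,dx-\sin\theta\,dy .
\end{equation}
The lines on which $x$ and $y$ are constant are Legendrian, and the contact planes make one left-handed turn per period along them.
To obtain the \emph{positive tube}, reduce $\theta$ modulo $2\pi$ and apply Giroux's flexibility theorem to the boundary of this solid torus. We arrange that it is ruled by Legendrian longitudes, relative to which the contact planes along the axis make one right-handed turn.
In both cases the boundary is convex, and each ruling crosses its dividing set twice per period.

Choose a sign for each edge, negative for the auxiliary edges. Keeping $G$ fixed, isotope the handle decomposition so that $H\subset N$ and each $1$-handle contains one period of the tube of its sign.
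We arrange that the faces leave the tube along rulings, in the direction of a transverse contact vector field, which is radial for a negative tube.
Outside the tubes, approximate the boundaries of the faces by Legendrian arcs with very negative twisting, so that all faces have ruled collars.

Let $\mathbf t=(t_e)$ be a vector of integers, each zero or of the chosen sign. Insert $|t_e|$ more periods in the cylinder of $e$.
The lengthened neighborhood, with its handles and faces, is diffeomorphic to the original one.
So we obtain a contact structure $\zeta_{\mathbf t}$ on $N$ whose twisting along $e$ is $t_e$. It still has a shrinking contact vector field.

The arc of the boundary of a face between its first and last tangencies in a tube is a \emph{side}.
A face has at most three sides. A side of $e$ contains $2|t_e|+O(1)$ tangencies, and $O(1)$ tangencies lie outside the sides. Here $O(1)$ is independent of $\mathbf t$, since there are finitely many choices of signs.

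\begin{lemma}\label{standard}
A position with twisting $\mathbf t$ can be isotoped, preserving $G$, so that $\xi=\zeta_{\mathbf t}$ near $H$ and the faces are convex.
The Legendrian isotopy class of $\phi(K)$ is then determined by $\mathbf t$ and by the way the chords pair their endpoints.
\end{lemma}

\begin{proof}
The structures $\xi$ and $\zeta_{\mathbf t}$ agree near the vertices and give the same framings of the edges. By the Legendrian neighborhood theorem they agree near $G$ after an isotopy.
Extend the shrinking flow to an isotopy of $S^3$ and pull $\xi$ back by it. Now the two structures agree on $N$. Then apply (C1).

Suppose two such positions have the same twisting and the same chords. By (C2) their contact structures agree near $H$ and the faces, after an isotopy fixed near $H$. By uniqueness on the ball they agree everywhere after a further isotopy.
This gives a coorientation preserving contactomorphism of $(S^3,\xi_{std})$ taking one image of $K$ to the other, and hence a Legendrian isotopy.
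\end{proof}

From now on all positions have this form.

\subsection{Chords.}
We say that a chord \emph{returns} to a side if both of its endpoints lie on that side.

\begin{lemma}\label{return}
Suppose a chord returns to a side of an edge $e$ with $t_e\ne0$. Then $t_e<0$ and $e$ is a stabilization in the complement of the other edges. In a minimal position, $e$ is not auxiliary.
\end{lemma}

\begin{proof}
An innermost returning chord gives a bypass along the side, by (C3).
If the tube is negative, extend the bypass radially to the axis. This gives a bypass along $e$, so $e$ destabilizes. For an auxiliary edge this lowers the weight.

If the tube is positive, attach the bypass to its boundary annulus. The effect on the dividing set is local, so we may compute it after closing the annulus up, abstractly, to a torus with a large number $n$ of periods.
Measure slopes so that the rulings have slope $0$ and the meridian has slope $\infty$. The dividing curves have slope $n$.
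By the bypass attachment rule \cite[Lemma 3.15]{H}, the new slope is the last Farey neighbor of $n$ which one meets on moving from $n$ upward through $\infty$ to $0$. This is $\infty$.
So the new annulus has a meridional dividing curve. Legendrian realization of a parallel curve gives an unknot with $tb=0$, which is impossible.
\end{proof}

Let $\sigma$ and $\sigma'$ be two sides of a face, neither of which has a returning chord. The chords joining $\sigma$ to $\sigma'$ are then consecutive and parallel. We call them a \emph{family}.

Suppose that both tubes are negative. By (C2) we may assume that, between two consecutive chords of the family, the characteristic foliation has a line of singularities joining the two tangencies, with leaves running from this line to the chords.
We obtain a \emph{ruled rectangle}. It is foliated by Legendrian arcs parallel to $\sigma$ and $\sigma'$, and its singular lines match consecutive tangencies of $\sigma$ with consecutive tangencies of $\sigma'$.

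Extend this ruling to a Legendrian line field near the rectangle, spanned by $\partial_\theta$ in the tubes.
The contact plane at a point projects to a line in the two-dimensional space of integral curves. Taking the direction of this line as a third coordinate identifies a thin neighborhood of the rectangle with a region in the model \eqref{model}. The rectangle lies over a segment of the $xy$-plane.

\section{Limits of minimal positions}\label{limits}

We will show that the weight $M$ of a minimal position satisfies
\begin{equation}\label{linear}
M\le C\Big(1+\sum_{e\subset K}|t_e|\Big)
\end{equation}
for a constant $C$ which does not depend on the position.
In this section and the next we assume that this is false. Then there are minimal positions, with contact structures $\xi_i$ and weights $M_i\to\infty$, for which $\sum_{e\subset K}|t_e|=o(M_i)$. We may assume that they use the same signs.

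\subsection{The limit.}
Measure height in the tube of an auxiliary edge $e$ by $\theta/2\pi M_i$. After passing to a subsequence, the range of heights converges to an interval $I_e$, and these intervals have total length $1$. We ignore those of length zero.
We may also assume that the two ends of each ruled rectangle between auxiliary sides converge. The limits are intervals of equal length, and the singular lines converge to an isometry between them.
This defines a system of isometries.

Only $o(M_i)$ chords have an endpoint outside the auxiliary sides. So by Lemma \ref{return}, on each side of $e$ the bases cover $I_e$ except for finitely many points.

Let $U\subset S^3\setminus K$ be the union of the open tubes $D^2\times \operatorname{int}I_e$ and of one \emph{band} $[0,1]\times(-1,1)\times J$ for each isometry, where $J$ is its open base. The band joins two tubes along the corresponding face.
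We call the last factor \emph{vertical} and the other factors \emph{horizontal}.
For a union of arcs $\Gamma$, its \emph{measure} $\lambda(\Gamma)$ is the total variation of the height along $\Gamma\cap U$. Thus $\lambda(G)=1$.

\begin{lemma}\label{lift}
After isotopies preserving $G$, the following hold on each compact subset of $U$, for large $i$.
\begin{enumerate}
\item Vertical arcs are Legendrian for $\xi_i$. Along a vertical arc of measure $l$, the contact planes make $lM_i+o(M_i)$ left-handed turns relative to the product framing.
\item Every fixed smooth horizontal arc $\gamma$ has a Legendrian \emph{lift}, obtained by moving its points vertically by $o(1)$. Along the lift, $\xi_i$ is tangent to the vertical surface over $\gamma$.
\end{enumerate}
Along the parts of the auxiliary edges outside $U$, the contact planes make $o(M_i)$ turns.
\end{lemma}

\begin{proof}
The tubes and the thin neighborhoods of the ruled rectangles are regions in the model \eqref{model}. Rescale $\theta$, and widen these neighborhoods by a linear map of the $xy$-plane. Such a map changes the angle coordinate by a bounded amount.
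The resulting regions can be placed so that they exhaust $U$, with the height equal to $\theta/2\pi M_i+o(1)$ in each of them, after a choice of origin and sign for $\theta$. This gives (1) and the last statement.

In the model, a plane arc is lifted by choosing $\theta$ continuously so that the contact plane contains its tangent line. For a fixed arc, $\theta$ varies by a bounded amount. The arc $\gamma$ passes through a fixed number of tubes and bands, so the height of its lift varies by $o(1)$.
\end{proof}

The next lemma turns minimality into a topological property of the limit.

\begin{lemma}\label{shortcut}
Let $\psi$ be a diffeomorphism of $S^3$ which is the identity near $K$. Suppose that the closure of $\psi(G)\setminus G$ consists of finitely many compact arcs in $U$. Then $\lambda(\psi(G))\ge1$.
\end{lemma}

\begin{proof}
Suppose $\lambda(\psi(G))<1$. After a small isotopy, the new arcs consist of finitely many alternately vertical and horizontal segments, and the measure is still less than $1$.
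Replace each horizontal segment by its lift, and adjust the ends of the vertical segments to match. For large $i$ this is a small isotopy, and the result is Legendrian for $\xi_i$.

Give $\psi(G)$ a fixed framing which is the product framing along the vertical segments, is vertical along the horizontal segments, and is given by $\xi_{std}$ outside $U$. It differs by fixed integers from the image under $\psi$ of the framing which $\xi_{std}$ gives to $G$.
By Lemma \ref{lift}, in the new marking each auxiliary edge $e$ has twisting $-\lambda(\psi(e))M_i+o(M_i)$. The graph $K$ and its twisting are unchanged.
We obtain a position of weight $\lambda(\psi(G))M_i+o(M_i)<M_i$, contradicting minimality.
\end{proof}

\subsection{Leaves.}
A regular orbit defines a connected horizontal surface in $U$, made of disks in the tubes and strips in the bands. The points where it meets $G$ are its \emph{punctures}. Each of its boundary curves runs along the boundary of a $3$-handle.

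\begin{lemma}\label{close}
Each of these boundary curves is closed, and passes along each tube at most once.
\end{lemma}

\begin{proof}
Otherwise the curve contains an arc which joins two different heights on the same tube, and does not meet this tube in between. The $3$-handle meets the tube in a single vertical strip. The arc and a segment in this strip form a simple closed curve, which bounds a disk in the $3$-handle.
Extend the disk radially to the axis of the tube. An isotopy across it replaces a vertical segment of $G$ by a horizontal arc. This contradicts Lemma \ref{shortcut}.
\end{proof}

The boundary curves therefore form finitely many parallel families. Fill each family with a \emph{prism} $D^2\times J$ in its $3$-handle, and let $\Uh$ be the union of $U$ and the prisms.
A regular orbit now defines a surface without boundary in $\Uh$, which we call a \emph{regular leaf}. Its \emph{cells} are its pieces in the tubes, bands and prisms.
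We measure length and distance in a leaf by the number of bands crossed.
Every compact subsurface $P$ of a regular leaf has a neighborhood $P\times J$ whose levels are horizontal.

Arcs in $\Uh$ can be pushed horizontally out of the prisms. So Lemma \ref{shortcut} also holds for arcs in $\Uh$.

Let $c\subset U$ be an oriented simple closed curve in a regular leaf. Choose an upward direction along $c$, and orient the leaf as seen from above.
For large $i$ the characteristic foliation of the leaf is nonsingular near $c$, because $\xi_i$ contains the vertical direction.
Let $\rho(c)$ be the number of counterclockwise turns of the tangent vector of $c$ relative to this foliation. It may depend on $i$. For large $i$, it does not change under a fixed isotopy of $c$ in $U$ through curves which are nowhere vertical.

As one moves up, the contact planes turn clockwise. So the lift of $c$ starting over a point $x$ ends over $x$, exactly $\rho(c)$ full turns below its starting point.
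If $\rho(c)=0$, the lift is a closed Legendrian curve, and its contact framing is the framing given by the leaf.

Suppose that $\rho(c)\ne0$ and that $x$ is the only puncture on $c$. We can replace the segment of $G$ between the two ends of the lift by the lift itself. We call this \emph{winding along $c$}.
The edge changes by a Dehn twist of the annulus $c\times J$, and the twisting of $\xi_i$ along it, relative to this annulus, increases by $|\rho(c)|$.

\begin{lemma}\label{index}
If $c$ is the counterclockwise boundary of a cell in a prism, then $\rho(c)=1$ for large $i$.
\end{lemma}

\begin{proof}
Push $c$ into $U$ so that it passes through exactly one puncture $x$, on an edge $e$. It then bounds a disk $D$ in the leaf, and the solid cylinder $D\times J$ meets $G$ only in $\{x\}\times J$.
If $\rho(c)=0$, the lift of $c$ is an unknot with $tb=0$. So $\rho(c)\neq0$, and we wind along $c$.

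The new edge is isotopic to the old one across the cylinder. It makes one turn of a helix, which is left-handed if $\rho(c)>0$ and right-handed if $\rho(c)<0$.
Hence the framing of the new edge by the annulus differs from that of the old edge by $-\operatorname{sign}\rho(c)$.
So $t_e$ increases by $|\rho(c)|-\operatorname{sign}\rho(c)$. By minimality this number is not positive, and so $\rho(c)=1$.
\end{proof}

Lemma \ref{index} plays the role of the holonomy computation in \cite{CGH}. It shows that the characteristic foliation extends over the cells in the prisms as a nonsingular line field. This has two consequences.
\begin{enumerate}
\item[(L1)] Every closed connected surface in $\Uh$ which is transverse to the vertical direction is a torus.
\item[(L2)] If $c$ bounds a disk in a regular leaf, then for large $i$ we have $\rho(c)=1$ if the disk is on the left of $c$, and $\rho(c)=-1$ if it is on the right.
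\end{enumerate}

\subsection{Approximation by tori.}
Two balls in leaves have the same \emph{pattern} if they correspond cell by cell, with corresponding cells in the same tube, band or prism. If an interval has been marked, the pattern also records which punctures lie in it.

\begin{lemma}\label{approx}
Let $X$ be a minimal component, possibly with a marked subinterval, and let $r>0$. There are finitely many tori in $\Uh$, transverse to the vertical direction and with some punctures marked, whose balls of radius $r$ have exactly the same patterns as those in the regular leaves of $X$.
\end{lemma}

\begin{proof}
We may assume $r\ge6$. Restrict the system to $X$, and regard as parameters the endpoints of its intervals, of its bases and of the marked interval.
The pattern of the ball about a regular point is determined by the position of this point relative to finitely many dividing points, which are rational linear combinations of the parameters, and by which short compositions are the identity.
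So the set of patterns is unchanged as long as the parameters satisfy a certain finite list of rational linear equations and strict inequalities.
We include in this list that the two bases of each isometry have equal length, and that the bases on each side cover the intervals. Choose a rational solution.

The new system has finite orbits, so its regular leaves are closed surfaces. Choose finitely many of them which together contain all the patterns.
Map the new intervals to the old ones by increasing homeomorphisms which match the dividing points, and join corresponding heights by slanted strips in the bands. The boundary curves then lie on the prisms, where we cap them off.
This embeds each of the surfaces in $\Uh$, transverse to the vertical direction. They are tori by (L1).
\end{proof}

The next proof uses the parallelity bundle of a normal surface, see \cite{La}.

\begin{lemma}\label{short}
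There is a number $k_0$ such that every torus $F\subset\Uh$ which is transverse to the vertical direction contains an essential simple closed curve of length at most $k_0$.
\end{lemma}

\begin{proof}
Choose a side $Y$ of $F$. Call a cell of $F$ \emph{matched} if the vertical segments leaving it into $Y$ reach another cell of $F$ in the same tube, band or prism.
In each tube, band or prism, only the highest and lowest cells can be unmatched. So the number of unmatched cells is bounded independently of $F$, and it is enough to show that their union contains an essential curve.

The matched cells form a subsurface $P$. Exchanging the ends of the vertical segments is a free involution $\iota$ of $P$.
If $F\setminus P$ contains no essential curve, then one component $P_1$ of $P$ is the complement of disjoint disks in $F$. It is the only component of genus one, so $\iota(P_1)=P_1$.

The midpoints of the vertical segments from $P_1$ form a surface. Each of its boundary curves is vertically parallel to a boundary curve of $P_1$, which bounds a disk in $F\setminus P_1$. Adding these annuli and disks gives a $2$-cycle modulo $2$.
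Join an interior point $p$ of $P_1$ to $\iota(p)$ in the interior of $P_1$, and close this path by the vertical segment. The resulting loop meets the cycle exactly once. This is impossible in $S^3$.
\end{proof}

\section{Non-existence of the limit}\label{nolimit}

We keep the assumption made at the start of Section \ref{limits}. We first exclude compact leaves by winding. We then exclude minimal components by Lemma \ref{shortcut}.

\begin{proposition}\label{compact}
No regular leaf is compact.
\end{proposition}

\begin{proof}
A compact regular leaf $F$ is a torus, by (L1). Choose an essential simple closed curve $c\subset F$ which bounds a disk in the complement of $F$ in $S^3$.
Choose disjoint curves $c_x\subset F\cap U$ parallel to $c$, one through each puncture $x$, and orient them coherently. The line field on $F$ is nonsingular, so $\rho(c_x)$ has the same value $\rho$ for all $x$.
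If $\rho=0$, the lift of $c_x$ is an unknot with $tb=0$. So $\rho\ne0$.

Wind along all the curves $c_x$. The new graph is the image of $G$ under a Dehn twist of $F\times J$ in the direction of $c$, which may be chosen to preserve each annulus $c_x\times J$.
This diffeomorphism is the identity near $K$, and it preserves the framings given by the annuli.
So we obtain a new marking in which the twisting has increased by $|\rho|$ at each puncture. This contradicts minimality.
\end{proof}

By Theorem \ref{imanishi} there is a minimal component $X$, which we now fix.
A \emph{vertical annulus} is an embedded annulus $A=c\times J$ in $U\setminus G$, with $J$ an open interval of heights, such that the curve $c_u=c\times\{u\}$ lies in a regular leaf of $X$ for each regular $u$.

Let $\Omega\subset J$ be the set of regular $u$ for which $c_u$ bounds a disk $D_u$ in its leaf, and let $w(u)$ be the number of punctures in $D_u$.
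Since disks have product neighborhoods, $\Omega$ is open in the set of regular points and $w$ is locally constant on $\Omega$.
By (L2) all the disks leave $A$ on the same side, which we call the \emph{inner} side.

\begin{lemma}\label{disks}
If $\Omega$ is dense in $J$, then $w$ is constant and $\Omega$ contains every regular point of $J$.
\end{lemma}

\begin{proof}
If $w$ is constant, the disks have bounded diameter. The ball of any given radius about a regular $c_u$ has the same pattern as the ball about a nearby curve with height in $\Omega$. So the second statement follows from the first.
Let $k$ be the minimum of $w$, and suppose that $w$ is not constant.

\textit{Step 1} (find an embedded sphere).
A disk $D_u$ meets $A$ in finitely many curves $c_{u'}$, and $D_{u'}\subset D_u$ for each of them.
Passing to an innermost disk, choose $q\in\Omega$ with $w(q)>k$ such that all the curves of $A$ in the interior of $D_q$ have $w=k$.
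Choose also $p_0\in\Omega$ with $w(p_0)=k$. Among the heights other than $q$ at which $D_q\cup D_{p_0}$ meets $A$, let $p$ be one closest to $q$. Then $w(p)=k$.

Move $p$ slightly towards $q$, to a regular height in a different leaf from $q$. We may assume $p<q$.
Now $D_p$ and $D_q$ are disjoint, and they meet $c\times[p,q]$ only in their boundaries. Together with $c\times[p,q]$ they form an embedded sphere.
Let $Q$ be the ball which it bounds on the inner side of $c\times[p,q]$.

\textit{Step 2} (describe the leaves in $Q$).
For regular $u\in(p,q)$, let $P_u$ be the component of the intersection of the leaf with $Q$ which contains $c_u$. We claim that $c_u$ is its only boundary curve.

Otherwise a path in $P_u$ joins the inner side of $c_u$ to the inner side of another curve $c_{u'}$. This path persists in nearby leaves. Since $\Omega$ is open and dense, we may assume $u,u'\in\Omega$.
Then each of the two curves lies in the interior of the disk bounded by the other. So the leaf is compact, which is a contradiction.

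It follows that $P_u=D_u$ for $u\in\Omega$. For any other regular $u$ the surface $P_u$ is noncompact, since a compact one would be parallel to nearby disks. In this case we set $w(u)=\infty$.

For $a<b$ in $\Omega\cap[p,q]$, the disks $D_a$ and $D_b$ cut a ball $Q[a,b]$ from $Q$. The surfaces $P_u$ are pairwise disjoint, and the bands preserve differences of heights. Therefore
\begin{equation}\label{lower}
\lambda(G\cap Q[a,b])\ge\int_a^b w(u)\,du .
\end{equation}

\textit{Step 3} (empty a ball).
Since $K$ is non-split, one of the two balls bounded by $\partial Q[a,b]$ is disjoint from $K$. Call it $B$, and view it as a solid cylinder with bottom $D_a$ and top $D_b$.
It contains no vertex, so $G\cap B$ is a tangle with its ends on the top and the bottom.

Compress this tangle into a thin collar of $D_b$, leaving $w(a)$ parallel strands which run to $D_a$. Move these strands into a thin collar of $D_a\cup(c\times[a,b])$, so that they run along $D_a$ and then up the annulus.
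The collars lie in $\Uh$, and the measure of the new tangle is as close to $w(a)(b-a)$ as we wish. By Lemma \ref{shortcut},
\begin{equation}\label{upper}
\lambda(G\cap B)\le w(a)(b-a).
\end{equation}

If $Q[p,b]$ is disjoint from $K$, then \eqref{lower} and \eqref{upper} give $w=k$ almost everywhere on $[p,b]$, and so $w(b)=k$. Since $w(q)>k$, the ball $Q$ contains $K$.

Let $u_0$ be the supremum of those $b$ for which $Q[p,b]$ is disjoint from $K$. Thin collars of $D_p$ and $D_q$ miss $K$, so $p<u_0<q$.
For $a<u_0<b$ in $\Omega\cap[p,q]$ we have $w(a)=k$ and $K\subset Q[a,b]$. So $B$ is the outside of $Q[a,b]$, and by \eqref{upper} the measure of $G\cap B$ tends to zero as $a$ and $b$ tend to $u_0$.
But $B$ contains a fixed collar of $D_q$, in which $G$ has positive measure because $w(q)>0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{exists}
There is a vertical annulus for which $\Omega$ is empty.
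\end{proposition}

\begin{proof}
Otherwise $\Omega$ is dense for every vertical annulus.
Simple closed curves of length at most $k_0$ in regular leaves have finitely many patterns, up to isotopy in the complement of the punctures. The heights at which a pattern occurs form finitely many intervals, and after a finite subdivision each of these carries a vertical annulus.
By Lemma \ref{disks}, all these curves bound disks of uniformly bounded diameter in their leaves.

Apply Lemma \ref{approx} with a radius large enough to contain any such curve together with its disk. We obtain a torus in which every simple closed curve of length at most $k_0$ bounds a disk. This contradicts Lemma \ref{short}.
\end{proof}

\begin{proposition}\label{annuli}
There is no vertical annulus for which $\Omega$ is empty.
\end{proposition}

\begin{proof}
Suppose that $A=c\times J$ is such an annulus. We construct a diffeomorphism which contradicts Lemma \ref{shortcut}.

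\textit{Step 1} (cut the leaves into annuli).
Cut the regular leaves of $X$ along the curves $c_u$. By uniform density, there is an $r_0$ such that every point is within distance $r_0$ of one of these curves.
Mark the interval $J$ in one tube through which $c$ passes, and apply Lemma \ref{approx} with a large radius.
The marked punctures determine disjoint simple closed curves on the resulting tori, and again every point is within distance $r_0$ of one of them.

A complementary piece with at most two boundary curves therefore has diameter bounded in terms of $r_0$ and the length of $c$. We take the radius larger than this bound.
If one of the curves were inessential, an innermost one would bound such a piece, and this disk would also occur in a regular leaf of $X$. Since $\Omega$ is empty, all the curves are essential.
So the pieces of the tori are annuli of bounded diameter. The same is then true of the pieces of the regular leaves of $X$.

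\textit{Step 2} (build a circle bundle).
These annuli form finitely many parallel families $S^1\times[0,1]\times J_j$, attached to the two sides of $A$.
Let $\Sigma$ be the surface obtained from a thickening of $J$ by attaching the rectangles $[0,1]\times J_j$ in the same way. It has a horizontal foliation with a transverse measure.

Shrink the intervals $J_j$ by a small amount $\eta$ at each end. The union of these families with a thin collar of $A$, also slightly shortened, is a compact circle bundle $W\subset\Uh$ over $\Sigma$.
Since $S^3$ contains no Klein bottle, $\Sigma$ is orientable and $W=\Sigma\times S^1$.
The intersection $G\cap W$ consists of vertical arcs across the families. We may choose the product structure so that they have the form $\alpha_l\times\{z_l\}$ with distinct $z_l\in S^1$.
As $\eta\to0$, their total measure tends to the length of $X$, which is positive.

\textit{Step 3} (shorten the arcs in the base).
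Choose intervals $J^1\supset J^2\supset\cdots$ in $J$ with lengths tending to zero. Every regular leaf of $\Sigma$ returns to $J^n$ in both directions, by uniform density.
The first return arcs form finitely many rectangles, which fill $\Sigma$ except for finitely many horizontal segments.
Adjacent rectangles are separated by a horizontal segment which runs from $J^n$, without meeting it again, to an endpoint of $J^n$ or of one of the attaching intervals. So the number of rectangles is bounded independently of $n$.

Let $\tau_n\subset\Sigma$ be the graph with one vertex, at $J^n$, whose edges are the cores of these rectangles.
An arc which crosses the edges of $\tau_n$ in $m$ points can be isotoped, fixing its ends, to an arc of measure at most $(m+1)|J^n|$. Indeed, we let it cross a rectangle at each of these points, and we push the rest of it close to the horizontal segments.

Up to diffeomorphisms of $\Sigma$ which fix the boundary, there are only finitely many embedded graphs with one vertex and a bounded number of edges.
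So there is an $n_0$, and for infinitely many $n$ there is such a diffeomorphism $f_n$ with $f_n(\tau_{n_0})=\tau_n$.
The number of intersections of $f_n(\alpha_l)$ with $\tau_n$ does not depend on $n$. So for large $n$ the arcs $f_n(\alpha_l)$ are isotopic to arcs whose total measure is less than half the length of $X$.

Fix such an $n$, and then take $\eta$ small. Extend $f_n\times id$ by the identity outside $W$, and follow it by these isotopies, each in its own level $\Sigma\times\{z_l\}$.
The resulting diffeomorphism is the identity near $K$ and lowers the measure of $G$. This contradicts Lemma \ref{shortcut}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extend}]
Propositions \ref{exists} and \ref{annuli} contradict each other, so \eqref{linear} holds.
Choose a marking of $K$ which realizes $\|L\|$, and a minimal position $\phi$ for $L$ with the same twisting on $K$. Then $L'=\phi(G_0)$ satisfies the required bound.
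\end{proof}

\section{Counting Legendrian graphs}\label{count}

It is known that the classical invariants do not determine Legendrian knots or graphs in general, see \cite{ENV} and \cite{OP}. In this section we show that they leave only polynomially many possibilities.

\begin{proof}[Proof of Theorem \ref{graphs}]
Suppose first that $K$ is non-split. Take $G_0=K$, and build $G$ from a triangulation with $E$ edges. Then both $G$ and $K$ have at most $E$ edges.
Call a marking of $K$ \emph{reduced} if no edge with $t_e<0$ can be destabilized.

\textit{Step 1} (destabilize).
Destabilizing an edge with $t_e<0$ lowers $\sum|t_e|$. So a graph with $\|L\|\le t$ is obtained by at most $t$ stabilizations from the image of a reduced marking with $\sum|t_e|\le t$.
The result depends only on the numbers of positive and negative stabilizations on each edge. For these there are $O(t^{2E})$ choices.

\textit{Step 2} (bound the twisting).
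For a reduced marking, choose a minimal position with the same image and the same twisting on $K$. By \eqref{linear}, all entries of its twisting vector $\mathbf t$ are $O(t)$. So there are $O(t^E)$ possible vectors.

\textit{Step 3} (count the chords).
Fix $\mathbf t$. By Lemma \ref{return}, no chord returns to a side of an edge with $t_e\ne0$. Only $O(1)$ chords have an endpoint outside such sides, and all other chords belong to families.
On a side of $e$, the sizes of the families add up to $2|t_e|+O(1)$. A face has at most three sides, so these equations determine the size of each family up to $O(1)$.

The chords of a face are determined by these sizes and by the diagram in which each family is replaced by a single chord. There are boundedly many such diagrams.
By Lemma \ref{standard}, each $\mathbf t$ therefore gives $O(1)$ Legendrian isotopy classes. In total there are $O(t^{3E})$ classes.

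Now suppose that $K$ is split into $K_1$ and $K_2$. Then $L$ is split into graphs $L_j$ of type $K_j$, with $\|L_j\|\le\|L\|$.
Make the splitting sphere convex. It bounds a standard contact ball on each side, so $L$ is the distant union of $L_1$ and $L_2$, and it is determined by their Legendrian isotopy classes. The polynomial bound follows by induction.

Finally, let $K$ be $3$-edge-connected, and suppose $tb\ge-t$ on every cycle of $L$. Since $tb$ is bounded above in each knot type, \eqref{tb} shows that the total twisting along each cycle is $O(t)$.
If an edge $e$ is not a loop, its ends are joined by two edge-disjoint paths $P_1$ and $P_2$ which avoid $e$.
Then $2t_e$ is the sum of the total twistings along $e\cup P_1$ and $e\cup P_2$, minus that along $P_1\cup P_2$. The last set is an edge-disjoint union of cycles. Hence $\|L\|=O(t)$.
\end{proof}

\begin{remark}
For graphs, the positive tubes cannot be avoided. In the non-destabilizable $\Theta$-graphs of \cite{LO}, the twisting of one edge tends to $+\infty$.
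\end{remark}

\begin{proof}[Proof of Theorem \ref{links}]
For a link each edge is a cycle. By \eqref{tb} and the upper bound on $tb$, the condition $tb\ge-t$ gives $\|L\|=O(t)$. So the Legendrian statement follows from Theorem \ref{graphs}.

For the transverse statement we need a bound on rotation numbers which is due to Etnyre \cite{Et}. We recall the argument.
Let $L_0$ be a non-destabilizable Legendrian knot of genus $g$ with $tb(L_0)\le-2$, and make a minimal genus Seifert surface convex.
For each region $R$ in the complement of the dividing set, let $\epsilon(R)$ be $\chi(R)$ minus half the number of arcs of $L_0$ in $\partial R$.
There is no contractible dividing curve and no boundary parallel dividing arc, so $\epsilon(R)\le0$.
The sum of the numbers $\epsilon(R)$ is $1-2g$, and their sum with the signs of the regions is $rot(L_0)$, see \cite{EH}. Hence $|rot(L_0)|\le2g-1$.

Every transverse knot $T$ is the positive push-off of a Legendrian knot, and negative stabilization does not change the push-off.
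So $T$ is the push-off of a knot $L$ obtained by $a$ positive stabilizations from a non-destabilizable knot $L_0$. Its self-linking number is
$$tb(L_0)-rot(L_0)-2a.$$
The number $rot(L_0)$ is bounded in terms of $g$. This follows from the previous paragraph if $tb(L_0)\le-2$, and from the Bennequin inequality otherwise. Also $tb(L_0)$ is bounded above.
So if the self-linking number is at least $-t$, both $a$ and $|tb(L_0)|$ are $O(t)$. Hence $\|L\|=O(t)$, and there are polynomially many possibilities for $L$, and so for $T$.
\end{proof}

\end{document}
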